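\documentclass[10pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\begin{document}
\title[Periodic laws on DGMs]{Periodic Laws of Finite Range Particle Systems\\ via Digraph Measures}
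\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mean field particle systems often oscillate, in the sense that their Vlasov equation (VE) has a stable limit cycle. It has been an open problem whether a continuous time interacting particle system (IPS) with finitely many spin values and \emph{finite range} can have a time-periodic law. We answer this in the affirmative, in two settings. (i) On a group with an interaction kernel of small spectral radius, every linearly stable cycle of the VE gives rise to an attracting periodic law. Here all rates are positive and three spin values suffice. The result covers nearest neighbour interaction on regular trees of large degree, and gives examples on every nonamenable group. (ii) On $\Z^d$, for every $d\ge3$, we construct a translation invariant nearest neighbour IPS with a translation invariant periodic law. Its rates are degenerate. Both proofs describe the network as a \emph{digraph measure} (DGM), in the terminology of Kuehn and Xu, and control the dynamics through averages over its fibres. For (i), the vertex space of the DGM is the probability space of the noise, and this makes the VE accurate for all times at a fixed degree.
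\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Collective rhythms occur in neural tissue, in chemical reactors and in ecosystems, even when no single unit keeps time \cite{GP15}. The usual explanation is a limit cycle of a mean field equation. Let us look at a simple model. Particles at sites $x$ carry spins $\sigma_x\in\Z_3$. Put $\zeta=e^{2\pi\ri/3}$ and let $z_x$ be the average of $\zeta^{\sigma_y}$ over the neighbours $y$ of $x$. The spin at $x$ jumps to $b\ne\sigma_x$ at rate
\begin{equation}\label{model}
 \tfrac13\bigl(1+2\operatorname{Re}(\zeta^{-b}w(z_x))\bigr),\qquad w(z)=\frac{(2+\ri)z}{1+8|z|^2}.
\end{equation}
On a large complete graph the order parameter follows $\dot z=w(z)-z$, which has a stable cycle. Now let each site have a fixed number of neighbours on an infinite graph. The error in the mean field equation no longer tends to zero, and nothing restores the phase of the oscillation once it is perturbed. Distant regions could drift apart in phase, and the law would then become stationary. Can the oscillation last forever?

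To make this precise, let $(P_t)$ be the semigroup of an IPS. A probability measure $\nu$ is a \emph{periodic law} if $\nu P_T=\nu$ for some $T>0$ while $t\mapsto\nu P_t$ is not constant. The problem is to find a periodic law for a time-homogeneous IPS with a finite spin space and finite range; see the discussion of periodic behaviour in \cite[Chap.~1]{Sw}.

\subsection{Brief review of periodic laws}
Periodic behaviour is well established for mean field models \cite{Sc85,DFR13,GP15}. For local interactions much less is known. On $\Z$ it cannot occur at finite range, by results of Mountford \cite{M95} and Ram\'{\i}rez and Varadhan \cite{RV96}. Grinstein et al.\ \cite{GMSB93} argued, by analogy with growing interfaces, that it should be possible on $\Z^d$ for $d>2$. Maes and Shlosman \cite{MS11} pointed out rotating states of the driven XY model in $d\ge3$, where the spins are continuous, and conjectured them for driven clock models. Jahnel and K\"ulske \cite{JK14} constructed periodic laws with finitely many spin values in $d\ge3$, and Jahnel and K\"oppl \cite{JK24} did so in $d=1,2$. Both constructions have interactions of unbounded range. In discrete time there are local examples \cite{CM11}, but there the synchronous update supplies a global clock. To our knowledge no finite range example with finitely many spin values was known in continuous time.

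\subsection{Contribution and main challenges}
Kuehn and Xu \cite{KX22} treat a sparse digraph as a map $x\mapsto\eta_x$ from vertices to measures, a DGM. Dynamics are then estimated fibre by fibre, and the density of the graph plays no role. This suggests comparing an IPS on a sparse graph with its VE, as we do in our first setting. Both of our constructions can be written in the language of DGMs.

First, an IPS on a group can be read as a single equation of characteristics on a DGM whose vertices are the realizations of the noise. On a nonamenable group this DGM can have finitely supported fibres and still be close, as an operator, to all-to-all coupling. The VE then holds with an error that does not grow in time. The main challenge is to pass from approximate to exact periodicity. Couplings do not suffice, because the discrepancies between two copies need not die out. We instead represent the derivative of the law by a field of signed measures on the same DGM, in which discrepancies cancel.

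Second, $\Z^d$ is amenable and this argument is not available. There we design a DGM whose iterated fibres spread quickly, and which can be wired into the lattice with bounded overlap. Averaging over the fibres removes the timing noise of the wires. The challenge is to do this with finitely many states per site and no global clock.

\subsection{Comparison with works in the literature}
\begin{itemize}
\item The results of \cite{KX22} hold on bounded time intervals and compare DGMs in the uniform bounded Lipschitz metric. We need unbounded times, and use ${\sf L}^2$ bounds on fibre averages instead.
\item In contrast to \cite{JK14,JK24}, our interactions have finite range. In contrast to \cite{MS11}, our spins take finitely many values, and no symmetry of the rates is used. Theorem~\ref{B} applies to an open set of models with positive rates. On $\Z^d$, however, we do not obtain the non-degeneracy of \cite{JK14}.
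\item The spectral bound in Lemma~\ref{le-gap} is known \cite{KT08,LN11,BSV15}. Representing derivatives by signed measures and likelihood ratios is standard in sensitivity analysis \cite{P96}. Section~\ref{s-lattice} borrows from hierarchical cellular automata \cite{G01}, from the trees of finite resistance in $\Z^3$ \cite{DS84}, and from protocols for concurrent reading and writing \cite{L77}.
\end{itemize}

\section{Overview of the main results}

\subsection{Summary of main results}
\subsubsection*{Assumptions}
Let $S$ be a finite set and $\cP(S)\subset\R^S$ the simplex of probability row vectors, with vertices $e_a$, $a\in S$. Let $H=\{v\in\R^S\colon\sum_av_a=0\}$.

\medskip
\noindent$\mathbf{(A1)}$ $\Gamma$ is a countable group with identity $o$, and $p$ is a finitely supported probability on $\Gamma$ with $p(o)=0$. The norm of convolution by $p$ on $\ell^2(\Gamma)$ is denoted by $\rho$.

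\medskip
\noindent$\mathbf{(A2)}$ $m\mapsto Q(m)$ is a $C^2$ map from $\cP(S)$ to the generators of Markov chains on $S$.

\medskip
\noindent$\mathbf{(A3)}$ There is $\alpha>0$ with $Q(m)_{ab}\ge\alpha$ for all $m$ and all $a\ne b$.

\medskip
\noindent$\mathbf{(A4)}$ The VE
\begin{equation}\label{VE}
\dot\mu=F(\mu):=\mu Q(\mu)
\end{equation}
has a non-constant solution $\gamma$ of period $T_0$. The Floquet multiplier $1$ of $\gamma$ on $H$ is algebraically simple, and all others have modulus less than $1$.

\medskip
Under $\mathbf{(A1)}$--$\mathbf{(A2)}$, consider the IPS on $S^\Gamma$ with generator
\begin{equation}\label{IPS}
\cL f(\sigma)=\sum_{x\in\Gamma}\sum_{b\in S}Q(m_x)_{\sigma_xb}\,f(\sigma^{x,b}),\qquad m_x=\sum_{y\in\Gamma}p(y)e_{\sigma_{xy}},
\end{equation}
where $\sigma^{x,b}$ is $\sigma$ with the spin at $x$ set to $b$. Assumption $\mathbf{(A1)}$ makes the range finite; $p$ need not be symmetric. Assumption $\mathbf{(A3)}$ says that all rates are positive, and $\mathbf{(A4)}$ is linear orbital stability. A \emph{factor law} is the law of an equivariant function of i.i.d.\ variables indexed by $\Gamma$. Homogeneous product measures are examples.

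\begin{main}\label{A}
Assume $\mathbf{(A1)}$--$\mathbf{(A2)}$, and start \eqref{IPS} from a factor law. Then the one-site marginal $\mu_t$ satisfies
\[
\E|m_x(t)-\mu_t|^2\le\rho^2,\qquad|\dot\mu_t-F(\mu_t)|\le C\rho,\qquad\text{for all }t\ge0,
\]
where $C$ depends only on $Q$.
\end{main}

\begin{main}\label{B}
Assume $\mathbf{(A2)}$--$\mathbf{(A4)}$. There are $\rho_0,\delta_1,C>0$, depending only on $Q$ and $\gamma$, such that the following holds for every $(\Gamma,p)$ satisfying $\mathbf{(A1)}$ with $\rho\le\rho_0$.
\begin{enumerate}
\item[(i)] The IPS \eqref{IPS} has a $\Gamma$-invariant periodic law $\nu^*$ of period $T$, with $|T-T_0|\le C\rho$. For $0\le t\le T$, the one-site marginal of $\nu^*P_t$ is within $C\rho$ of $\gamma(t)$.
\item[(ii)] If $\nu$ is a factor law whose one-site marginal is within $\delta_1$ of the orbit of $\gamma$, then there is $t_*\in\R$ such that $\nu P_{t+t_*}f-\nu^*P_tf\to0$ exponentially fast as $t\to\infty$, for every local $f$.
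\end{enumerate}
\end{main}

\begin{main}\label{C}
For every $d\ge3$ there are a finite set $S$ and a translation invariant IPS on $S^{\Z^d}$ with a translation invariant periodic law. Each transition of this IPS reads and changes only one site and one of its nearest neighbours.
\end{main}

In particular, the theorem of \cite{M95,RV96} does not extend to $d\ge3$.

\subsection{Brief description of methods}
Theorem~\ref{A} follows from the spectral gap of the DGM. For Theorem~\ref{B} we define a return map on factor laws, using a Poincar\'e section for the one-site marginal. The mean of a tangent field follows the linearized VE up to $O(\rho)$, and its fluctuations are damped. Hence the return map contracts tangent fields. Any two factor laws are joined by a path with bounded tangent fields, so the iterates converge.

For Theorem~\ref{C}, small machines at level $k$ of a hierarchy keep an estimate of the time by averaging $3^{d-1}$ estimates from level $k+1$. These arrive through wires of length $O(6^k)$. Up to powers of $k$, level $k$ contributes $(6/3^{d-1})^k$ to the variance at the bottom, and this is summable for $d\ge3$.

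\subsection*{Outline of the paper}
Section~\ref{s-prel} fixes notation and introduces the Bernoulli DGM. Section~\ref{s-tangent} studies the linearized dynamics on it, and Section~\ref{s-lattice} contains the lattice construction. Examples are given in Section~\ref{s-appl} and open questions in Section~\ref{s-disc}. The main results are proved in Section~\ref{s-proof}, and the lemmas and propositions in the appendices.

\section{Preliminaries}\label{s-prel}
\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_2$ for the ${\sf L}^2$ norm of a random vector. A function of the configuration is \emph{local} if it depends on a finite set $\supp f$ of sites. Let $\osc_xf$ be the largest change of $f$ caused by changing the spin at $x$, and let $\|f\|_{\osc}=\sum_x\osc_xf$.

\subsection*{The forward equation}
All our systems are homogeneous, of finite range, and have bounded rates. We use the following standard facts \cite[Thm.~I.3.9]{Li85}, \cite[Chap.~4]{Sw}. The generator $\cL$ defines a Feller semigroup $(P_t)$, and the process can be built equivariantly from independent Poisson clocks. For local $f$ and $t_0<\infty$,
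\begin{equation}\label{osc}
\|P_tf\|_{\osc}\le e^{ct}\|f\|_{\osc},\qquad\sum_x\sup_{t\le t_0}\osc_x(P_tf)<\infty,
\end{equation}
with $c$ depending on the system. A family $(\chi_t)_{t\ge0}$ of linear functionals on local functions \emph{solves the forward equation} if
\[
\chi_t(f)=\chi_0(f)+\int_0^t\chi_s(\cL f)\,\rd s,\qquad|\chi_t(f)|\le c_t(1+\#\supp f)\|f\|_\infty,
\]
with $c_t$ locally bounded.

\begin{lemma}\label{le-unique}
A solution of the forward equation is determined by $\chi_0$.
\end{lemma}
The proof is given in Appendix~\ref{a-prel}.

\subsection*{Digraph measures}
A DGM on a measurable space $X$ is a bounded measurable map $x\mapsto\eta_x$ into the finite positive measures on $X$ \cite{KX22}. The \emph{fibre} $\eta_x$ describes the vertices to which $x$ listens. We write $\eta\varphi(x)=\int\varphi\,\rd\eta_x$.

Assume $\mathbf{(A1)}$. Let $X=\Omega^\Gamma$ carry the product measure $\mu_X$ of a standard probability space $\Omega$. The shifts $(\theta_x\omega)_z=\omega_{xz}$ preserve $\mu_X$ and satisfy $\theta_y\theta_x=\theta_{xy}$. The \emph{Bernoulli DGM} is
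\[
\eta_\omega=\sum_yp(y)\,\delta_{\theta_y\omega},\qquad\omega\in X.
\]
A \emph{factor} is a random field of the form $Z_x=\varphi(\theta_x\omega)$. Its local averages are fibre averages: $\sum_yp(y)Z_{xy}=\eta\varphi(\theta_x\omega)$. All-to-all coupling is the DGM with constant fibre $\mu_X$, and the next lemma compares the two.

\begin{lemma}\label{le-gap}
For every vector-valued $\varphi\in{\sf L}^2(\mu_X)$,
\[\|\eta\varphi-\E\varphi\|_2\le\rho\,\|\varphi-\E\varphi\|_2.\]
Moreover $\sum_yp(y)^2\le\rho^2$.
\end{lemma}
The proof is recalled in Appendix~\ref{a-prel}. We enlarge $\Omega$ whenever fresh randomness is needed. In particular, if $\sigma(0)$ is a factor then so is $\sigma(t)$.

\section{Linearized dynamics on the Bernoulli DGM}\label{s-tangent}
In this section we assume $\mathbf{(A1)}$--$\mathbf{(A3)}$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $Q$ and $\gamma$.

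\subsection{Tangent equation}
For a function $f$, let $f_x(\sigma)\in\R^S$ be the vector with entries $f(\sigma^{x,a})$. It does not depend on $\sigma_x$.

\begin{definition}
A \emph{tangent field} is a factor $(\sigma_x,G_x)_{x\in\Gamma}$ with values in $S\times H$ and $G_x\in{\sf L}^2$. It \emph{represents} the functional
\[
\chi(f)=\sum_x\E\bigl[G_x\cdot f_x(\sigma)\bigr].
\]
\end{definition}
Since $G_x\in H$, we have $|\chi(f)|\le C\|G_o\|_2\|f\|_{\osc}$. For example, $G_x=e_{\sigma_x}Q(m_x)$ represents $f\mapsto\E\,\cL f(\sigma)$, the direction of the flow. We measure tangent fields in a smoothed $\ell^1$ norm.

\begin{lemma}\label{le-norm}
There is a norm $N$ on $H$, depending only on $Q$, such that $N^2$ has a Lipschitz gradient and
\[DN(v)[vQ(m)]\le-\alpha N(v),\qquad v\in H\setminus\{0\},\ m\in\cP(S).\]
\end{lemma}

\begin{proposition}\label{pr-tangent}
Let $(\sigma(0),G(0))$ be a tangent field, and let $\sigma(t)$ evolve by \eqref{IPS}. There are tangent fields $(\sigma(t),G(t))$ whose functionals solve the forward equation. If $\rho$ is below a constant depending only on $Q$, then $g=\E G_o$ and $u=\|N(G_o)\|_2$ satisfy, for almost every $t$,
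\begin{equation}\label{tangent-est}
|\dot g-DF(\mu_t)g|\le C\rho u,\qquad\frac{\rd}{\rd t}u^2\le-\alpha u^2+C|g|^2 .
\end{equation}
\end{proposition}
Lemma~\ref{le-norm} and Proposition~\ref{pr-tangent} are proved in Appendix~\ref{a-tangent}.

\subsection{Return map}
Assume also $\mathbf{(A4)}$, and let $\mathsf M$ be the monodromy matrix of $\gamma$ on $H$. Then $H=\R\dot\gamma(0)\oplus E$, where $E$ is $\mathsf M$-invariant. Choose a norm $|\cdot|_*$ on $H$ and $\theta<1$ with $|\mathsf Mv|_*\le\theta|v|_*$ on $E$. Let $\ell$ be the linear form on $H$ with kernel $E$ and $\ell(\dot\gamma(0))=1$. Fix a closed interval $I\subset[T_0/2,3T_0/2]$, centred at $T_0$, on which $\ell(\dot\gamma)\ge3/4$.

Let $\cK_\delta$ be the set of factor laws whose one-site marginal $\mu$ satisfies $\mu-\gamma(0)\in E$ and $|\mu-\gamma(0)|_*\le\delta$.

\begin{proposition}\label{pr-return}
There are $\delta_0,\beta>0$, $C_1\ge1$ and $\vartheta<1$, depending only on $Q$ and $\gamma$, such that the following holds whenever $C_1\rho\le\delta\le\delta_0$.
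\begin{enumerate}
\item[(i)] For $\nu\in\cK_\delta$ we have $|\mu_t-\gamma(t)|\le C\delta$ on $[0,2T_0]$ and $\ell(\dot\mu_t)\ge1/2$ on $I$. There is a unique $\tau=\tau(\nu)\in I$ with $\mu_\tau-\gamma(0)\in E$. It is interior to $I$, $|\tau-T_0|\le C\delta$, and $\cR\nu:=\nu P_\tau\in\cK_\delta$.
\item[(ii)] Let $(\sigma,G)$ be a tangent field with $\sigma\sim\nu\in\cK_\delta$ and $\E G_o\in E$. Evolve it as in Proposition~\ref{pr-tangent}, and put
\[
G_x^+=G_x(\tau)+\kappa\,e_{\sigma_x(\tau)}Q(m_x(\tau)),
\]
where $\kappa$ is the unique number for which $\E G_o^+\in E$. With $[G]=|\E G_o|_*+\beta\|N(G_o)\|_2$, we have
\[[G^+]\le\vartheta[G],\qquad|\kappa|\le C[G].\]
\end{enumerate}
\end{proposition}
The proof is given in Appendix~\ref{a-return}.

\section{A digraph measure wired into $\Z^d$}\label{s-lattice}
Fix $d\ge3$, and put $B=3^{d-1}$ and $s_k=2\cdot6^k$. In this section and in Appendix~\ref{a-lattice}, constants $C$ depend only on $d$.

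\subsection{The digraph and its wires}
A \emph{node of level} $k\ge0$ is a triple $(k,n,j)$ with $n\in\Z^d$ and $j\in\{0,\dots,3^k-1\}^{d-1}$. Extend $j$ to a vector $\hat\jmath$ with $d$ entries by setting $\hat\jmath_d=(j_1+\dots+j_{d-1})\bmod3^k$. The \emph{position} of the node is
\[
s_kn+2^k\bigl(2\hat\jmath+(1,\dots,1)\bigr).
\]
It lies in the \emph{block} $s_kn+[0,s_k)^d$, and its coordinates are odd multiples of $2^k$. The $B$ \emph{suppliers} of the node are
\[
\bigl(k+1,\lfloor n/6\rfloor,j+3^ka\bigr),\qquad a\in\{0,1,2\}^{d-1}.
\]
Passing to a supplier appends one ternary digit to each entry of $j$. So the iterated suppliers of any node form a $B$-ary tree. Each node of positive level supplies $6^d$ nodes. Nodes of level $0$ are called \emph{roots}; they have density $2^{-d}$.

Join each supplier to each node that it supplies by a \emph{wire}, the lattice path that corrects the coordinates $1,\dots,d$ one after the other. A wire ending at level $k$ stays in the supplier's block and has at most $ds_{k+1}$ edges. The \emph{register} of a node of level $k$ is the segment of $k+1$ sites that starts at its position and runs in the first coordinate direction.

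\begin{lemma}\label{le-overlap}
Every site of $\Z^d$ lies on at most $C$ wires and registers of nodes.
\end{lemma}
The proof is given in Appendix~\ref{a-lattice}.

\subsection{The particle system}\label{s-machines}
Cut each wire ending at level $k$ into consecutive stretches of $k+1$ sites, leaving a shorter remainder at the end. Each stretch is the register of a \emph{relay} of level $k$. Nodes and relays are called \emph{machines}. The \emph{input} of a relay is the preceding machine on its wire, which is the supplier in the case of the first relay. The $B$ inputs of a node are the last machines on its incoming wires; on a wire without relays this is the supplier itself.

Let $L$ and $q$ be positive integers, to be chosen. A register of level $k$ stores a \emph{pointer} bit and two \emph{buffers}. Each buffer holds an element of $B^{-2k}\Z/q\Z$, written with one digit per site: an integer digit in $\Z_q$ and $k$ fractional digits in base $B^2$. The buffer indicated by the pointer is \emph{displayed}, and the other is \emph{hidden}. A machine of level $k$ alternates between two phases.
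\begin{itemize}
\item \emph{Work.} Clear the hidden buffer. For each input in turn, inspect its pointer; then add the buffer so indicated, rounded down to $k$ fractional digits, to the machine's own hidden buffer modulo $q$. Finally flip the machine's own pointer.
\item \emph{Rest.} Sweep along the machine's own register $L(k+1)$ times, without changing any buffer or pointer.
\end{itemize}

This program is run by a \emph{head}, a finite automaton that moves on a \emph{tape}. The tape is a lattice walk of length at most $C(k+1)$ that follows the wires and passes along the machine's own register and those of its inputs. By Lemma~\ref{le-overlap}, all tapes together visit each site at most $C$ times.

The head adds digit by digit. It keeps the inspected pointer, the current digit and the carry in its memory, which is cleared when a work phase starts. It records its progress with a bounded number of markers on the tape, and the sweeps of a rest phase are counted by moving a marker along the register $L$ times. Thus one automaton serves all levels. A work phase takes at most $C_0(k+1)^2$ steps, with $C_0$ depending only on $d$. A rest phase takes between $L(k+1)^2$ and $CL(k+1)^2$ steps. The positions of the head and markers, the current instruction and the machine's own pointer run through a fixed cycle that does not depend on the data. We call this the \emph{control cycle}.

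We encode all this as an IPS. The spin at a site consists of a bounded number of slots. A slot is empty or holds one tape cell, with its digits, markers, head (if present) and \emph{static labels}. The labels give the direction and slot of the adjacent cells, the role of the cell, and the slot at the same site in which the digits of an input are found. A root also carries a static \emph{offset} in $\Z_q$. Every head performs one step at rate $1$. A step is void if the labels do not fit together. The spin space $S$ is finite, the generator $\cL$ is translation invariant, and each step involves at most two neighbouring sites.

\subsection{Equation of characteristics}
For $K\ge1$ we define the \emph{truncated system}. Keep the nodes of level at most $K$ and the wires between them, and choose the labels $s_K$-periodically in space. Run the heads for all $t\in\R$, independently and with their control cycles in equilibrium. The nodes of level $K$ have no inputs. In a work phase that started at time $s$, such a node writes $B^{-K}s$, rounded down to $K$ fractional digits, modulo $q$. All other machines obey $\cL$.

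Every buffer is overwritten once per control cycle. By induction along the inputs, the configuration at time $t$ is therefore a function of the past of the heads. Its law is $qB^K$-periodic in $t$.

Let $\eta_w$ be the uniform probability on the inputs of the machine $w$. For an input $c$, let $t-D_{w,c}(t)$ be the time at which $w$ inspected the pointer of $c$ in its last work phase completed by time $t$. For a node $w$ of level $K$, let $t-D_w(t)$ be the starting time of that phase. The equation of characteristics on the DGM $\eta$ is
\begin{equation}\label{charac}
\xi_w(t)=\int\xi_c\bigl(t-D_{w,c}(t)\bigr)\,\rd\eta_w(c),
\end{equation}
with $\xi_w(t)=t-D_w(t)$ at level $K$. A node of level $k$ is designed to display $B^{-k}\xi_w(t)$ modulo $q$. This scaling turns the average in \eqref{charac} into a sum, which makes sense modulo $q$.

\begin{proposition}\label{pr-clock}
There are $L$ and $q$, depending only on $d$, with the following property. For every $K$, the offsets $c_r$ of the roots $r$ can be chosen $s_K$-periodically so that the number $v_r(t)$ displayed by $r$ satisfies
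\[
\Bigl|\E\,e^{2\pi\ri(v_r(t)+c_r)/q}-e^{2\pi\ri t/q}\Bigr|\le\tfrac12,\qquad t\in\R.
\]
\end{proposition}
The proof is given in Appendix~\ref{a-lattice}.

\section{Applications}\label{s-appl}
\subsection{A three-state model}
We check the assumptions for \eqref{model}. Let $S=\Z_3$ and $z(m)=\sum_am_a\zeta^a$. For $a\neq b$, let $Q(m)_{ab}=\pi_b(m)$ be the rate \eqref{model} evaluated at $z(m)$. Since $|w|\le\sqrt{5/32}$, Assumptions $\mathbf{(A2)}$--$\mathbf{(A3)}$ hold with $\alpha=1/15$. We have $\sum_b\pi_b=1$ and $\sum_b\pi_b\zeta^b=w$. So \eqref{VE} reads $\dot\mu=\pi(\mu)-\mu$, that is, $\dot z=w(z)-z$. In polar coordinates,
\[
\dot r=r\Bigl(\frac2{1+8r^2}-1\Bigr),\qquad\dot\phi=\frac1{1+8r^2}.
\]
The circle $r^2=1/8$ lies inside the triangle $z(\cP(S))$. It is a cycle of period $4\pi$ with nontrivial multiplier $e^{-4\pi}$, so $\mathbf{(A4)}$ holds.

\subsection{Trees and nonamenable groups}
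\begin{corollary}
For all large $n$, the nearest neighbour model \eqref{model} on the $n$-regular tree has a periodic law, with period $4\pi+O(n^{-1/2})$. Every countable nonamenable group carries a homogeneous finite range IPS with three spin values, positive rates and a $\Gamma$-invariant periodic law.
\end{corollary}
\begin{proof}
We use two results of Kesten \cite{K59a,K59b}. The tree is the Cayley graph of the free product of $n$ copies of $\Z_2$, and simple random walk on it has $\rho=2\sqrt{n-1}/n$. A nonamenable group has a finitely supported symmetric probability $p_0$ of norm $\varrho<1$. The convolution power $p_0^{*k}$ has norm $\varrho^k$ and mass at most $\varrho^k$ at $o$. Conditioning it to avoid $o$ gives $\rho\le\varrho^k/(1-\varrho^k)$. In both cases Theorem~\ref{B} applies once $n$ or $k$ is large.
\end{proof}

\section{Discussion and outlooks}\label{s-disc}
The system in Theorem~\ref{C} is artificial. It has labels that never change, and its periodic law is not claimed to be attracting. We do not obtain a periodic law on $\Z^d$ with both finite range and positive rates. That would require either a way to repair the wiring against noise or a different mechanism. In particular, the behaviour of \eqref{model} on $\Z^3$ remains open.

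The case $d=2$ also remains open. Our variance estimate needs the branching number $3^{d-1}$ to exceed the factor $6$ by which the wires grow, and this fails in the plane. Finally, Theorem~\ref{B} says nothing about the large finite graphs that approximate a tree. On them the phase should diffuse slowly, and it would be interesting to find the time scale.

\section{Proofs of main results}\label{s-proof}
\subsection{Proof of Theorem~\ref{A}}
At each time, $e_{\sigma_x(t)}$ is a factor with mean $\mu_t$ and variance at most $1$, and $m_x(t)$ is its fibre average. Lemma~\ref{le-gap} gives $\|m_x(t)-\mu_t\|_2\le\rho$. By \eqref{IPS},
\[
\dot\mu_t=\E\bigl[e_{\sigma_x}Q(m_x)\bigr]=F(\mu_t)+\E\bigl[e_{\sigma_x}(Q(m_x)-Q(\mu_t))\bigr],
\]
and the last term is $O(\rho)$ because $Q$ is Lipschitz.\qed

\subsection{Proof of Theorem~\ref{B}}
Let $C_1\rho\le\delta_0$, so that Proposition~\ref{pr-return} applies on $\cK=\cK_{\delta_0}$.

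\medskip\noindent\emph{Step I. A path between two laws.}
Let $\nu^0,\nu^1\in\cK$ be realized by independent factors $\sigma^0,\sigma^1$, and let $U_x$ be i.i.d.\ uniform on $[0,1]$. Put $\sigma^\lambda_x=\sigma_x^1$ if $U_x<\lambda$ and $\sigma^\lambda_x=\sigma^0_x$ otherwise. The law $\nu^\lambda$ of $\sigma^\lambda$ lies in $\cK$, since its marginal is affine in $\lambda$. For local $h$, the product rule gives
\begin{equation}\label{russo}
\frac{\rd}{\rd\lambda}\nu^\lambda(h)=\chi^\lambda(h):=\sum_x\E\bigl[(e_{\sigma^1_x}-e_{\sigma^0_x})\cdot h_x(\sigma^\lambda)\bigr].
\end{equation}
By freezing the spins outside growing finite sets, and by dominated convergence, \eqref{russo} extends to continuous $h$ with $\|h\|_{\osc}<\infty$. The functional $\chi^\lambda$ is represented by $G_x=e_{\sigma^1_x}-e_{\sigma^0_x}$, which satisfies $\E G_o\in E$ and $[G]\le C$. By \eqref{osc}, the map $(\lambda,t)\mapsto\nu^\lambda P_tf$ is $C^1$ for local $f$.

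\medskip\noindent\emph{Step II. Contraction along the path.}
Let $t_0=0$ and $t_{n+1}(\lambda)=t_n(\lambda)+\tau(\cR^n\nu^\lambda)$. These functions are $C^1$, by Proposition~\ref{pr-return}(i) and the implicit function theorem. Put
\[
\chi_n(f)=\frac{\rd}{\rd\lambda}\cR^n\nu^\lambda(f)=\chi^\lambda(P_{t_n}f)+t_n'\,\nu^\lambda P_{t_n}\cL f .
\]
We claim that $\chi_n$ is represented by a tangent field $(\sigma,G^n)$ with $\sigma\sim\cR^n\nu^\lambda$, $\E G^n_o\in E$ and $[G^n]\le C\vartheta^n$. Step I gives this for $n=0$.

Suppose it holds for $n$. By \eqref{osc}, the family
\[
s\mapsto\chi^\lambda(P_{t_n+s}f)+t_n'\,\nu^\lambda P_{t_n+s}\cL f
\]
solves the forward equation and starts at $\chi_n$. By Lemma~\ref{le-unique}, it is represented by the evolved field $G^n(s)$ of Proposition~\ref{pr-tangent}. Taking $s=\tau=t_{n+1}-t_n$, we see that $\chi_{n+1}$ is represented by
\[
G_x^{n+1}=G_x^n(\tau)+(t_{n+1}'-t_n')\,e_{\sigma_x(\tau)}Q(m_x(\tau)).
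\]
Testing with one-site functions shows that $\E G^{n+1}_o$ is the $\lambda$-derivative of the marginal of $\cR^{n+1}\nu^\lambda$. Hence it lies in $E$. So $t'_{n+1}-t'_n$ is the number $\kappa$ of Proposition~\ref{pr-return}(ii), and the claim follows. We also get $|t'_{n+1}-t'_n|\le C\vartheta^n$. Integration over $\lambda$ yields
\begin{equation}\label{contraction}
|\cR^n\nu^1(f)-\cR^n\nu^0(f)|\le C\vartheta^n\|f\|_{\osc},\qquad|\tau(\cR^n\nu^1)-\tau(\cR^n\nu^0)|\le C\vartheta^n .
\end{equation}

\medskip\noindent\emph{Step III. The periodic law.}
Apply \eqref{contraction} with $\nu^1=\cR\nu^0$. Then $\cR^n\nu^0$ converges weakly to a $\Gamma$-invariant probability $\nu^*$, and $\tau(\cR^n\nu^0)$ converges to some $T\in I$, both at rate $\vartheta^n$. By \eqref{contraction} the limits do not depend on $\nu^0\in\cK$. The Feller property gives $\nu^*P_T=\nu^*$.

Choose for $\nu^0$ the product measure with marginal $\gamma(0)$. Its iterates stay in $\cK_{C_1\rho}$, so Proposition~\ref{pr-return}(i) gives the bounds in (i). Since $\gamma$ is not constant, neither is $\nu^*P_t$ when $\rho$ is small.

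\medskip\noindent\emph{Step IV. Attraction.}
Let $\nu$ be as in (ii). By Theorem~\ref{A} and Gronwall's inequality, its marginal stays within $C(\delta_1+\rho)$ of a time shift of $\gamma$ on $[0,3T_0]$. As $\gamma$ crosses $\gamma(0)+E$ transversally, $\nu P_t\in\cK$ for some $t$, provided $\delta_1$ and $\rho$ are small. So we may assume $\nu\in\cK$. By Step III, $t_n-nT$ converges exponentially fast to some $t_*$. By \eqref{osc} and \eqref{contraction}, $\nu P_{t_n+s}f-\nu^*P_sf\to0$ exponentially fast, uniformly in $s\in[0,T]$. Since $t\mapsto\nu P_tf$ is Lipschitz, (ii) follows.\qed

\subsection{Proof of Theorem~\ref{C}}
Take $L$, $q$ and the offsets from Proposition~\ref{pr-clock}. Let $\nu^K_t$ be the average of the laws of the truncated system at the times $t+iq$, $0\le i<B^K$, and over all translations by vectors in $[0,s_K)^d$. Then $\nu^K_t$ is translation invariant and $q$-periodic in $t$.

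Let $f$ be local. Spins change only when a head steps, so $t\mapsto\nu^K_t(f)$ is Lipschitz, uniformly in $K$. The truncated system departs from $\cL$ only in what is written on the registers of level $K$, and in the heads of their nodes. Each site of these registers has a coordinate divisible by $2^K$. So only a fraction $O(2^{-K})$ of the translates of $\supp f$ meets or neighbours such a site. Hence
\[
\Bigl|\nu^K_t(f)-\nu^K_0(f)-\int_0^t\nu_s^K(\cL f)\,\rd s\Bigr|\le C_f\,2^{-K}t .
\]
By compactness and a diagonal argument, a subsequence converges weakly, for every $t$, to a translation invariant, $q$-periodic family $\nu_t$. This family solves the forward equation, so $\nu_t=\nu_0P_t$ by Lemma~\ref{le-unique}.

Let $f$ be the one-site function that equals $e^{2\pi\ri(v+c)/q}$ if the origin carries a root with displayed number $v$ and offset $c$, and equals $0$ otherwise. Proposition~\ref{pr-clock} gives $|2^d\nu_t(f)-e^{2\pi\ri t/q}|\le1/2$. Thus $\nu_0\ne\nu_{q/2}$, and $\nu_0$ is a periodic law.\qed

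\appendix
\section{Proofs of Lemmas~\ref{le-unique} and \ref{le-gap}}\label{a-prel}
\begin{proof}[Proof of Lemma~\ref{le-unique}]
By linearity assume $\chi_0=0$. There is a constant $r\ge1$, depending on the system, with the following property. If $\#\supp f\le a$, then $\cL f$ is a sum of at most $ra$ functions, each with support of size at most $a+r$ and norm at most $r\|f\|_\infty$. Iterating the forward equation $n$ times gives
\[
|\chi_t(f)|\le\Bigl(\sup_{s\le t}c_s\Bigr)(1+a+nr)\|f\|_\infty\frac{(r^2t)^n}{n!}\prod_{i<n}(a+ir).
\]
This tends to $0$ if $r^3t<1$. The bound on $t$ does not depend on $f$, so the argument can be repeated on successive intervals.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le-gap}]
Let $\varphi=\E\varphi+\sum_A\varphi_A$ be the orthogonal Hoeffding decomposition, indexed by the nonempty finite sets $A\subset\Gamma$. Put $n(A)=\|\varphi_A\|_2$. The component of $\eta\varphi$ indexed by $A$ is $\sum_yp(y)\varphi_{y^{-1}A}\circ\theta_y$, and its norm is at most $\sum_yp(y)n(y^{-1}A)$.

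Fix $A_0$ and put $\tilde n(x)=n(xA_0)$. The stabilizer of $A_0$ has finite order $s$. The squared norms of the components of $\eta\varphi$ on the orbit of $A_0$ sum to at most $s^{-1}\|p*\tilde n\|_{\ell^2}^2\le\rho^2s^{-1}\|\tilde n\|^2_{\ell^2}$. The right side is $\rho^2$ times the same sum for $\varphi$. Now sum over the orbits. The last assertion follows by convolving $p$ with the indicator of $o$.
\end{proof}

\section{Proofs of Lemma~\ref{le-norm} and Proposition~\ref{pr-tangent}}\label{a-tangent}
\begin{proof}[Proof of Lemma~\ref{le-norm}]
For $0<s\le1$, let $n_a=(v_a^2+s^2|v|^2)^{1/2}$ and $N(v)=\sum_an_a$. This is a norm, it is smooth away from $0$, and $N\ge|\cdot|$. By homogeneity, $N^2$ has a Lipschitz gradient.

By $\mathbf{(A3)}$, for $v\in H$ we can write $vQ(m)=v\tilde Q-\alpha(\#S)v$, where $\tilde Q$ is the generator with off-diagonal entries $Q(m)_{ab}-\alpha$. Put $t_a=v_a/n_a\in[-1,1]$. Since $n_a\ge s|v|$, we have $|v_a|-v_at_a\le s^2|v|^2/n_a\le s|v|$. Therefore
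\[
DN(v)[v\tilde Q]=\sum_{a\ne b}\tilde Q_{ab}\,v_a(t_b-t_a)+\sum_a\frac{s^2\,v\cdot v\tilde Q}{n_a}\le Cs|v|,
\]
with $C$ independent of $s$. As $DN(v)[v]=N(v)$ and $\#S\ge2$, it suffices to take $Cs\le\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-tangent}]
\emph{Step I. Construction.}
For $b\ne\sigma_z$, let $c_{z,b}(\sigma)=Q(m_z)_{\sigma_zb}\ge\alpha$, and let $M_{z,b}$ be the compensated count of the jumps of the spin at $z$ to $b$. Sums over $b$ below are restricted to $b\ne\sigma_z$. For $x\ne z$ put
\[
\Delta^{x,a}_{z,b}=c_{z,b}(\sigma^{x,a})-c_{z,b}(\sigma),\qquad\text{so that}\quad|\Delta^{x,a}_{z,b}|\le Cp(z^{-1}x).
\]
Define the $H$-valued quantities
\[
J_x^{z,b}=\sum_aG_x(a)\Delta^{x,a}_{z,b}(e_a-e_{\sigma_x}),\qquad R_z=\sum_{x\ne z}\sum_{a,b}G_x(a)\Delta_{z,b}^{x,a}(e_b-e_{\sigma_z}).
\]
Let $G(t)$ solve
\begin{equation}\label{SDE}
\rd G_x=\bigl(G_xQ(m_x)+R_x\bigr)\rd t+\sum_{z\ne x}\sum_b\frac{J_x^{z,b}}{c_{z,b}}\,\rd M_{z,b},
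\end{equation}
with the integrands evaluated at $t-$. This is a linear system with bounded coefficients of finite range. Picard iteration converges in $\sup_x\E\sup_{s\le t}|G_x(s)|^2$. Each iterate is a factor jointly with $\sigma$, and hence so is the limit.

\medskip\noindent\emph{Step II. The forward equation.}
Let $f$ be local and write $\nabla_{z,b}f(\sigma)=f(\sigma^{z,b})-f(\sigma)$. Neither $G_x$ nor $f_x(\sigma)$ changes when the spin at $x$ jumps. By \eqref{SDE}, the drift of $G_x\cdot f_x(\sigma)$ is
\begin{equation}\label{drift}
\bigl(G_xQ(m_x)+R_x\bigr)\cdot f_x+\sum_{z\ne x}\sum_b\bigl(c_{z,b}G_x+J_x^{z,b}\bigr)\cdot\nabla_{z,b}f_x .
\end{equation}
On the other hand, $m_x$ does not depend on $\sigma_x$, so
\[
G_x\cdot(\cL f)_x=G_xQ(m_x)\cdot f_x+\sum_{z\ne x}\sum_{a,b}G_x(a)\bigl(c_{z,b}+\Delta^{x,a}_{z,b}\bigr)\nabla_{z,b}f(\sigma^{x,a}).
\]
In the terms containing $\Delta$, substitute
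\[
\nabla_{z,b}f(\sigma^{x,a})=(e_a-e_{\sigma_x})\cdot\nabla_{z,b}f_x+\nabla_{z,b}f(\sigma).
\]
The first summand produces $J_x^{z,b}\cdot\nabla_{z,b}f_x$. The second, after summation over $x$, produces $\sum_zR_z\cdot f_z$. All sums are finite. Thus $\sum_xG_x\cdot(\cL f)_x$ equals the sum of \eqref{drift} over $x$, and taking expectations gives the forward equation.

\medskip\noindent\emph{Step III. Estimates.}
Changing the spin at $xy$ to $a$ changes $m_x$ by $p(y)(e_a-e_{\sigma_{xy}})$. Since $G_{xy}\in H$, Taylor's formula gives
\[
R_x=e_{\sigma_x}DQ(m_x)[\bar G_x]+O\Bigl(\sum_yp(y)^2|G_{xy}|\Bigr),\qquad\bar G_x=\sum_yp(y)G_{xy}.
\]
By Lemma~\ref{le-gap}, the remainder has ${\sf L}^2$ norm $O(\rho^2u)$, and $\|\bar G_x-g\|_2\le C\rho u$. Also $\|m_x-\mu_t\|_2\le\rho$ and $|g|\le u$. Hence
\begin{gather*}
\E R_x=\mu_tDQ(\mu_t)[g]+O(\rho u),\qquad\|R_x\|_2\le C|g|+C\rho u,\\
\E[G_xQ(m_x)]=gQ(\mu_t)+O(\rho u).
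\end{gather*}
As $DF(\mu)g=gQ(\mu)+\mu DQ(\mu)[g]$, the first bound in \eqref{tangent-est} follows. Next,
\[
\sum_{z,b}\frac{|J_x^{z,b}|^2}{c_{z,b}}\le C|G_x|^2\sum_zp(z^{-1}x)^2\le C\rho^2|G_x|^2.
\]
It\^o's formula for $N(G_x)^2$ and Lemma~\ref{le-norm} now give
\[
\frac{\rd}{\rd t}u^2\le-2\alpha u^2+Cu\bigl(|g|+\rho u\bigr)+C\rho^2u^2.
\]
For small $\rho$, Young's inequality yields the second bound in \eqref{tangent-est}.
\end{proof}

\section{Proof of Proposition~\ref{pr-return}}\label{a-return}
(i) Let $\Phi_t$ be the fundamental matrix of $\dot v=DF(\gamma(t))v$, so that $\Phi_{T_0}=\mathsf M$. Put $v_t=\mu_t-\gamma(t)$. By Theorem~\ref{A} and Gronwall's inequality, and since $\rho\le\delta$,
\[
v_t=O(\delta),\qquad v_t=\Phi_tv_0+O(\delta^2+\rho),\qquad0\le t\le2T_0 .
\]
Also $\dot\mu_t=\dot\gamma(t)+O(\delta)$, so $\ell(\dot\mu_t)\ge1/2$ on $I$ for small $\delta_0$. Since $\mathsf Mv_0\in E$, we have $\ell(\mu_{T_0}-\gamma(0))=O(\delta^2+\rho)$. So $\tau$ exists, is unique, and satisfies $\tau=T_0+O(\delta^2+\rho)$. Consequently
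\[
|\mu_\tau-\gamma(0)|_*\le\theta\delta+C(\delta^2+\rho).
\]
This is at most $\delta$ if $\delta_0$ is small and $C_1$ is large.

(ii) Write $g_0,u_0$ for the initial values. Since $|g|\le u$, the second bound in \eqref{tangent-est} gives $u\le Cu_0$ on $[0,2T_0]$. By the first bound and (i), $\dot g=DF(\gamma)g+O(\delta u_0)$. Hence
\[
g(t)=\Phi_tg_0+O(\delta u_0),\qquad g(\tau)=\mathsf Mg_0+O(\delta u_0).
\]
We have $\E G^+_o=g(\tau)+\kappa\dot\mu_\tau$ and $\ell(\mathsf Mg_0)=0$. So $\kappa=-\ell(g(\tau))/\ell(\dot\mu_\tau)=O(\delta u_0)$. Put $\theta'=e^{-\alpha T_0/4}$. Integrating the second bound in \eqref{tangent-est} and using $\tau\ge T_0/2$, we obtain
\[
|\E G_o^+|_*\le\theta|g_0|_*+C\delta u_0,\qquad\|N(G_o^+)\|_2\le\theta'u_0+C|g_0|_*+C\delta u_0 .
\]
Therefore
\[
[G^+]\le(\theta+C\beta)|g_0|_*+\bigl(\theta'+C\delta+C\delta/\beta\bigr)\beta u_0 .
\]
Choose first $\beta$ and then $\delta_0$ so small that both brackets are at most some $\vartheta<1$.\qed

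\section{Proofs of Lemma~\ref{le-overlap} and Proposition~\ref{pr-clock}}\label{a-lattice}
\begin{proof}[Proof of Lemma~\ref{le-overlap}]
Suppose a site lies on the $i$-th leg of the wire from $(k+1,n',j')$ to $(k,n,j)$. Each of its coordinates other than the $i$-th is a coordinate of one of the two positions. It is thus an odd multiple of $2^k$ or of $2^{k+1}$, which leaves at most $2d$ values of $k$.

Fix $k$ and $i$. We have $\hat\jmath'\equiv\hat\jmath\pmod{3^k}$ in all $d$ entries, so the site determines $d-1$ entries of $\hat\jmath$. Any $d-1$ entries of $\hat\jmath$ determine $j$. The site also determines $n'$, because the wire stays in the supplier's block. There remain $6^d$ choices for $n$ and $B$ choices for $j'$.

If a site lies on the register of a node, its last $d-1$ coordinates determine $k$, $j$ and $n_2,\dots,n_d$. Its first coordinate then determines $n_1$, since $k+1\le s_k$.
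\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-clock}]
Fix a root $r$ and a time $t$. The machines reached from $r$ by following inputs form a finite tree $\mathcal T$. Let $\varphi_w$ be the probability that the walk from $r$ with transition kernel $\eta$ visits $w$. At level $k$, the tree $\mathcal T$ has $B^k$ nodes, each with $\varphi_w=B^{-k}$. It has at most $C6^kB^k$ relays of level $k$, each with $\varphi_w=B^{-k-1}$.

\medskip\noindent\emph{Step I. Variance.}
The delays of $w$ form a stationary process that depends only on the head of $w$. Each delay is at most the time taken by the last $CL(k+1)^2$ steps of that head, where $k$ is its level. Looking backwards from a fixed time, the steps again form a Poisson process of rate $1$. So the delays have second moments at most $CL^2(k+1)^4$.

Put $y_w(t)=t-\xi_w(t)$. By \eqref{charac},
\[
y_w(t)=\int\Bigl(D_{w,c}(t)+y_c\bigl(t-D_{w,c}(t)\bigr)\Bigr)\rd\eta_w(c).
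\]
By induction, $y_w$ is stationary and depends only on the heads in the subtree of $w$. The processes $y_c$ are thus independent of each other and of the head of $w$. Conditioning on that head gives
\[
\Var y_w\le CL^2(k+1)^4+\sum_c\eta_w(\{c\})^2\Var y_c .
\]
Iterating over $\mathcal T$, we obtain
\[
\Var y_r\le CL^2\sum_{w\in\mathcal T}\varphi_w^2\,(k_w+1)^4\le CL^2\sum_{k\ge0}(k+1)^4(6/B)^k=:V,
\]
where $k_w$ is the level of $w$. Since $B\ge9$, $V$ is finite. It depends on neither $K$ nor $q$.

\medskip\noindent\emph{Step II. Reading errors.}
Unfolding \eqref{charac} from $\xi_r(t)$ evaluates each $w\in\mathcal T$ at a single time. This time depends only on the heads strictly between $w$ and $r$ and, if $w\ne r$, on the head of $r$. It selects one work phase of $w$. Call the reading of an input $c$ in that phase \emph{spoiled} if $c$ writes into the inspected buffer between the inspection and the end of the phase. A reading that is not spoiled returns the number that $c$ displayed at the time of inspection.

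Before $c$ can write into a displayed buffer, it must flip its pointer and complete a rest phase. So if $w$ has level $k$, a spoiled reading requires at least $L(k+1)^2$ steps of $c$ during the selected work phase. The duration $\mathsf T$ of that phase is a sum of at most $C_0(k+1)^2$ independent standard exponential variables, and it is independent of the head of $c$. The number $Z$ of steps of $c$ in the phase therefore satisfies
\[
\E(4/3)^Z=\E e^{\mathsf T/3}\le(3/2)^{C_0(k+1)^2}.
\]
By Markov's inequality, the probability that some reading is spoiled is at most
\[
\sum_{k\ge0}C(6B)^k\bigl((3/2)^{C_0}(3/4)^L\bigr)^{(k+1)^2}.
\]
Fix $L$ so large that this is at most $1/8$.

\medskip\noindent\emph{Step III. Rounding.}
Suppose that no reading is spoiled. We have $\varphi_w=\sum_c\varphi_c$, summed over the inputs of $w$. By induction from level $K$, each machine $w$ displays $\varphi_w\xi_w$ modulo $q$ at its selected time, minus the rounding errors made in its subtree. Rounding occurs in only two places. A number is rounded when it passes from level $k+1$ to level $k$; this happens $B^{k+1}$ times, each with error less than $B^{-2k}$. It is also rounded at the $B^K$ nodes of level $K$, each with error less than $B^{-2K}$. The total error is at most $2B+1$. Hence
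\[
v_r(t)\equiv t-y_r(t)-\varepsilon\pmod q,\qquad0\le\varepsilon\le2B+1 .
\]

Let $c_r=\lfloor\E y_r\rfloor\bmod q$. This does not depend on $t$ and is $s_K$-periodic in $r$. By Steps I--III,
\[
\Bigl|\E\,e^{2\pi\ri(v_r(t)+c_r)/q}-e^{2\pi\ri t/q}\Bigr|\le\frac14+\frac{2\pi}q\bigl(\sqrt V+2B+2\bigr).
\]
This is at most $1/2$ for large $q$.
\end{proof}
\end{document}
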